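# Koszul monoids: dependence on the characteristic and failure of shellability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ring of a homogeneous affine monoid is Koszul over a field exactly when all intervals of the monoid are Cohen–Macaulay over that field. We determine how this property can depend on the field. The characteristics in which it fails are either all of them or a recursively enumerable set of primes. Every such set occurs, both for a normal lattice polytope and for a projective monomial curve.

We also construct normal polytopes that are Koszul over every field but not homotopy Cohen–Macaulay, and we show that a homotopy Cohen–Macaulay one need not be shellable. This solves a problem of Björner and Welker. The main tool is a topological criterion that controls all intervals of a monoid at once.

## 1 Introduction

This paper is about the following question. If a toric ring is Koszul, must there be a combinatorial reason, such as a shelling, that works over all fields simultaneously? We begin with the definitions needed to make this precise.

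A *homogeneous monoid* $\Lambda$ is a submonoid of a lattice generated by a finite subset of an affine hyperplane that misses the origin. The *rank* $\operatorname{rk}\lambda$ is the number of generators in any expression of $\lambda$. We write $\mu\le\lambda$ if $\lambda-\mu\in\Lambda$. Two families matter here.

* For a lattice polytope $P$, let $\Lambda_P$ consist of all lattice points in the cone over $P\times\{1\}$. We call $P$ and $\Lambda_P$ *normal* if the lattice points of $P\times\{1\}$ generate $\Lambda_P$.
* A *monomial curve* is a monoid generated by finitely many vectors $(a,1)\in\mathbb N^2$. It arises by deleting generators from a Veronese monoid in two variables.

We call $\Lambda$ shellable, homotopy Cohen–Macaulay, or Cohen–Macaulay over a field $\Bbbk$ if all its intervals have that property. Then

$$\text{shellable}\Rightarrow\text{homotopy CM}\Rightarrow\text{CM over every field}\Rightarrow\text{CM over some field}.\tag{1}$$

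Peeva, Reiner and Sturmfels [PRS, Corollary 2.2] showed that $\Lambda$ is Cohen–Macaulay over $\Bbbk$ if and only if the ring $\Bbbk[\Lambda]$ is Koszul. The pinched Veronese monoids have served as a test case. Their rings are Koszul [CHTV, Ca], and Tancer [Ta] proved that they are shellable in at least four variables.

Björner and Welker [BW, Section 5, Problem (2)] asked about the general situation. Can a monoid be Cohen–Macaulay over one field and not over another? If so, can the good or the bad characteristics, or both, be infinite in number? Can it be Cohen–Macaulay over a field without being homotopy Cohen–Macaulay? We answer all three questions.

Let $\operatorname{Bad}(\Lambda)\subseteq\{0,2,3,5,\dots\}$ be the set of characteristics in which $\Bbbk[\Lambda]$ is not Koszul.

**Theorem 1.1.** *For a set $\mathcal S$ of characteristics, the following are equivalent.*

1. *$\mathcal S=\operatorname{Bad}(\Lambda)$ for a homogeneous monoid $\Lambda$.*
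2. *$\mathcal S=\operatorname{Bad}(\Lambda_P)$ for a normal polytope $P$.*
3. *$\mathcal S=\operatorname{Bad}(\Lambda)$ for a monomial curve $\Lambda$.*
4. *$\mathcal S$ contains all characteristics, or $\mathcal S$ is a recursively enumerable set of primes.*

Thus some normal polytope is Koszul only in characteristic zero, and another fails to be Koszul exactly at the primes $p\equiv1\pmod 4$. The second theorem shows that no implication in (1) can be reversed.

**Theorem 1.2.**

1. *There is a normal polytope of dimension $7$ whose ring is Koszul if and only if $\operatorname{char}\Bbbk\ne2$.*
2. *There are a normal polytope and a monomial curve that are Koszul over every field but have a two-dimensional open interval that is not simply connected. In particular, they are not shellable.*
3. *There is a normal polytope whose monoid is homotopy Cohen–Macaulay but not shellable.*

It is easy to place one complicated interval in a monoid. The difficulty is to keep the infinitely many other intervals Cohen–Macaulay, and our criteria are designed for that.

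**Smooth polytopes.** Our constructions do not address Bøgvad's conjecture that smooth normal polytopes are Koszul. We also note that the polytopes in Theorem 1.1 have large dimension, and that the proof of Theorem 1.2(3) is an existence proof.

**A consequence in commutative algebra.** An algebra is *LG-quadratic* if it is the quotient of an algebra with a quadratic Gröbner basis by a regular sequence of linear forms. Such algebras are Koszul. The converse fails for general algebras [Co], and it is open for the cubic pinched Veronese ring [Be].

**Corollary 1.3.** *There is a normal polytope $P$ such that $\mathbb C[\Lambda_P]$ is Koszul but not LG-quadratic. In particular, it has no quadratic Gröbner basis in any coordinates.*

*Proof.* Apply Theorem 1.1 to the set of all primes. An LG-quadratic presentation would be defined over a finitely generated subring of $\mathbb C$. By generic freeness, after inverting one element of that subring, the Gröbner basis, the regular sequence and the isomorphism persist modulo every maximal ideal. The ring would then be Koszul over a finite field. ∎

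**Related work.** Anick [An] encoded Diophantine equations in graded algebras, and Roos [Ro] found commutative quadratic algebras whose Koszulness depends arithmetically on a parameter. These rings are not toric. Roos and Sturmfels [RS] found monomial curves with an irrational Poincaré series, and Koszul ones without a quadratic Gröbner basis.

The passage from Cohen–Macaulay complexes to linear resolutions is due to Eagon and Reiner [ER]. D'Alì and Venturello [DV] used idealization to turn Cohen–Macaulay flag complexes into Koszul algebras, which are not domains. We use both ideas. The ring-theoretic Cohen–Macaulay property of monoid rings, which is a different property, is known to depend on the field; see [BLR].

Our first criterion is a topological and relative form of the theorem that high Veronese subrings are Koszul [Ba, ERT]. Its proof is modelled on the algebraic argument in [CHTV]. The converse direction has an algebraic counterpart in [Bl].

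**Structure.** Section 2 states three criteria, and Section 3 proves them. Section 4 prepares the linear algebra behind Theorem 1.1, which is proved in Section 5. Section 6 compares Koszulness with shellability and proves Theorem 1.2. Its part on polytopes can be read directly after Section 2.

## 2 Method for controlling all intervals

**Topological preliminaries.** We identify a finite poset with its order complex. Our topological statements can be read in two *senses*: homotopically, or over a fixed field $\Bbbk$. The objects we construct never depend on the sense.

For a finite complex $X$, let $\eta(X)$ be the supremum of the integers $s$ such that $X$ is $(s-2)$-connected. Over $\Bbbk$ we require instead that $\tilde H_i(X;\Bbbk)=0$ for $i\le s-2$. Thus $\eta(X)\ge0$ always, $\eta(X)\ge1$ means that $X$ is nonempty, and $\eta(X)=\infty$ if $X$ is contractible. We use three standard facts; see [Bj].

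* **(T1)** For joins, $\eta(X*X')\ge\eta(X)+\eta(X')$.
* **(T2)** Let $X'$ be $X$ with a cone attached over a subcomplex $L$. If $\eta(X)\ge s$ and $\eta(L)\ge s-1$, then $\eta(X')\ge s$. If $\eta(X')\ge s$ and $\eta(L)\ge s$, then $\eta(X)\ge s$.
* **(T3)** If an order-preserving self-map $f$ of a poset satisfies $f\le\mathrm{id}$ or $f\ge\mathrm{id}$, then the poset is homotopy equivalent to the image of $f$.

Adding an element to a poset attaches a cone over its *link*, the join of the part below it and the part above it.

Every interval of $\Lambda$ is a translate of a lower interval. Hence $\Lambda$ is Cohen–Macaulay if and only if $\eta((0,\lambda))\ge\operatorname{rk}\lambda-1$ for all $\lambda\ne0$. A pure complex with facets of size $r$ is Cohen–Macaulay if and only if $\eta(\operatorname{lk}F)\ge r-|F|$ for every face $F$.

**Algebraic preliminaries.** For a standard graded algebra $B$ and a finitely generated graded module $M$, put
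$$\operatorname{reg}_BM=\sup\{j-i:\operatorname{Tor}^B_i(M,\Bbbk)_j\ne0\}.$$
So $B$ is Koszul if and only if $\operatorname{reg}_B\Bbbk=0$. We use the following known results.

* **(A1)** Koszulness passes to tensor products, to fibre products over $\Bbbk$, and to graded algebra retracts. It lifts from an associated graded algebra. For a linear non-zero-divisor $\ell$, the algebra $B$ is Koszul if and only if $B/(\ell)$ is [BF, PP].
* **(A2)** If $B$ is Koszul and $S$ is the polynomial ring on $B_1$, then $\operatorname{reg}_BM\le\operatorname{reg}_SM$ [AE]. Moreover, $\operatorname{reg}_BM\le j$ if and only if $\operatorname{reg}_BM_{\ge j}\le j$, because $M/M_{\ge j}$ has regularity less than $j$.
* **(A3)** If $B'$ is a quotient of a Koszul algebra $B$ and $\operatorname{reg}_BB'=0$, then a $B'$-module has a linear resolution over $B'$ if and only if it has one over $B$ [PP, Chapter 2, §5].
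* **(A4)** Let $B$ be Koszul and let $M\neq 0$ be generated in degree $0$. The idealization $B\ltimes M(-1)$ is Koszul if and only if $\operatorname{reg}_BM=0$. This follows from the graded form of Gulliksen's formula for its Poincaré series [Gu].

**Partial Veronese monoids.** Let $T$ be a homogeneous monoid with generating set $X\sqcup Y$. Assume that there is an additive map $(\alpha,\beta):T\to\mathbb N^2$ sending $X$ to $(1,0)$ and $Y$ to $(0,1)$. Let $\Gamma$ be the submonoid generated by $X$, and put
$$K(p)=\{\gamma\in\Gamma:0<\gamma\le p\},\qquad T^{(h)}=\{p\in T:h\text{ divides }\beta(p)\}.$$
The monoid $T^{(h)}$ is homogeneous, with rank function $\alpha+\beta/h$.

**Theorem 2.1 (Criterion I).** *There is an integer $h_0$, depending only on $T$ and its bigrading, such that $T^{(h)}$ is Cohen–Macaulay for all $h\ge h_0$, provided that*

1. *$\Gamma$ is Cohen–Macaulay, and*
2. *$\eta(K(p))\ge\alpha(p)$ for every $p\in T$.*

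For $X=\emptyset$ both conditions are automatic. So all high Veronese submonoids of any homogeneous monoid are homotopy Cohen–Macaulay. This gives the combinatorial explanation requested in the first part of [BW, Problem (3)].

**From polyhedra to normal polytopes.** Let $\Gamma=C\cap G$ be a normal monoid, where $C$ is a full-dimensional cone for the lattice $G$. Extend its rank function to a linear form $\deg$. A *$\Gamma$-polyhedron* is a nonempty rational polyhedron $\Pi$ with recession cone $C$. Put $J_0=\Gamma$ and $J_d=d\Pi\cap G$ for $d\ge1$. For $y\in J_d$ put
$$K_d(y)=\{\gamma\in\Gamma\setminus\{0\}:y-\gamma\in J_d\}.$$

Suppose that $\deg\ge m$ on $\Pi$, where $m$ is an integer. We call $J_d$ *linear* if $\eta(K_d(y))\ge\deg y-dm$ for all $y\in J_d$. The set $J_0$ is always linear, since $K_0(y)$ is a cone for $y\neq0$. The bar complex gives
$$\operatorname{Tor}_i^{\Bbbk[\Gamma]}(\Bbbk[J_d],\Bbbk)_y\cong\tilde H_{i-1}(K_d(y);\Bbbk),$$
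as in [PRS, HRW]. So over a field, $J_d$ is linear exactly when $\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[J_d]\le dm$.

**Theorem 2.2 (Criterion II).** *Assume that $K_d(y)\ne\emptyset$ whenever $y\in J_d$ and $\deg y>dm$. Then there is a normal polytope $P$ of dimension $\operatorname{rank}G+1$ with the following properties.*

1. *If $\Gamma$ is Cohen–Macaulay and every $J_d$ is linear, then $\Lambda_P$ is Cohen–Macaulay.*
2. *For $y\in J_1$, the poset $K_1(y)$ is a homotopy retract of an interval $(0,\lambda)$ of $\Lambda_P$ with $\operatorname{rk}\lambda=\deg y-m+1$. Hence $J_1$ is linear if $\Lambda_P$ is Cohen–Macaulay.*

It is essential that $\Pi$ may have fractional vertices. This allows $J_1$ to be complicated while all other $J_d$ are automatically linear, and it leads to the following form of the criterion.

**Corollary 2.3.** *Let $\Gamma$ be normal and Koszul over every field, let $\Pi$ be a $\Gamma$-polyhedron, and let $m_0\in\mathbb Z$. There is a normal polytope $P$ such that, for every field,*
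$$\Bbbk[\Lambda_P]\text{ is Koszul}\iff\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[\Pi\cap G]\le m_0.$$

**From finite lower sets to curves.** Let $E$ be a finite lower set in a homogeneous monoid $\Gamma$, containing all generators. Write $\Bbbk[E]$ for the quotient of $\Bbbk[\Gamma]$ by the monomials outside $E$.

**Theorem 2.4 (Criterion III).** *There is a monomial curve $\Lambda$ such that, for every field, $\Bbbk[\Lambda]$ is Koszul if and only if $\Bbbk[E]$ is Koszul. Every interval $[0,\varepsilon]$ with $\varepsilon\in E$ is isomorphic to an interval of $\Lambda$.*

## 3 Proofs of the criteria

### 3.1 Three lemmas on connectivity

The first lemma is a version of Quillen's fibre lemma [Qu].

**Lemma 3.1.** *Let $f:A\to A'$ be an order-preserving map of finite posets. Suppose that $\eta(A)\ge s$ and that $\eta(f^{-1}(A'_{\le q}))+\eta(A'_{>q})\ge s-1$ for all $q\in A'$. Then $\eta(A')\ge s$.*

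*Proof.* Order $A\sqcup A'$ by adding the relations $a<q$ for $f(a)\le q$. By (T3), this poset is homotopy equivalent to $A'$. Build it from $A$ by adding the elements of $A'$ from top to bottom. The link of $q$ is $f^{-1}(A'_{\le q})*A'_{>q}$, so (T1) and (T2) apply. ∎

**Lemma 3.2.** *Let $A$ and $A'$ be posets with least elements $0$, and let $S$ be a finite nonempty lower set in $A\times A'$. For $(0,b)\in S$, define the slice $S_b=\{a\ne0:(a,b)\in S\}$. If every slice has $\eta\ge s$, then $\eta(S\setminus\{(0,0)\})\ge s$.*

*Proof.* The elements with $a\ne0$ form a poset homotopy equivalent to $S_0$, by (T3). Add the elements $(0,b)$ with $b\ne0$ from bottom to top. The upper part of the link of $(0,b)$ is $\{(a,b')\in S:a\ne0,\ b'\ge b\}$, which is homotopy equivalent to $S_b$. Apply (T1) and (T2). ∎

Next let $T$ be any monoid generated by a finite set $Z$ of lattice points in an open half-space. For $Y\subseteq Z$ and $p\in T$, consider the simplicial complex
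$$D_Y(p)=\Big\{F\subseteq Y:p-\sum_{y\in F}y\in T\Big\}.$$

**Lemma 3.3.** *There is a constant $\nu$ such that $D_Y(p)$ is contractible whenever every expression of $p$ in terms of $Z$ has more than $\nu$ summands from $Y$.*

*Proof.* Call $w\in\mathbb N^Z$ *standard* if it is the lexicographically least expression of its sum. The nonstandard vectors form an upper set. By Dickson's lemma, the coordinates of its minimal elements are bounded by some $\mu$. Put $\nu=\mu|Y|$.

For a face $F$, let $w(F)$ be the indicator vector $\mathbf 1_F$ plus the standard expression of $p-\sum_{y\in F}y$. If $F'\subseteq F$, then $w(F')\le w(F)$ lexicographically. So the values of $w$ filter $D_Y(p)$ by subcomplexes.

The faces with a given value $w$ are the sets $F\subseteq Y$ for which $w-\mathbf 1_F$ is standard. Choose $y\in Y$ with $w_y>\mu$. Whether $w-\mathbf 1_F$ is standard does not depend on whether $y\in F$. Hence these faces come in pairs $F$, $F\cup\{y\}$. The first layer of the filtration is therefore a cone. Each later layer is added by elementary expansions, in order of increasing $|F|$. ∎

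### 3.2 Proof of Theorem 2.1

Take $\nu$ from Lemma 3.3 and let $h\ge h_0=\max(\nu,1)$. Put $U=\Gamma\times\mathbb N^Y$, with the natural surjection $u\mapsto\bar u$ onto $T$. We use $\alpha$, $\beta$ and $U^{(h)}$ for $U$ as well, and we write $\operatorname{rk}=\alpha+\beta/h$. For $p\in T$ put
$$W(p)=\{u\in U\setminus\{0\}:\bar u\le p\}.$$

*Step 1. For every $p\in T$,*
$$\eta(W(p))\ge\alpha(p)+\lceil\beta(p)/h\rceil-1.\tag{2}$$

The slices of $W(p)\cup\{0\}$ in the direction of $\Gamma$ are the posets $K(p-\bar v)$ with $v\in\mathbb N^Y$ and $\bar v\le p$. Lemma 3.2 gives $\eta(W(p))\ge\alpha(p)$, which proves (2) when $\beta(p)\le h$.

The slices in the other direction are homotopy equivalent to the complexes $D_Y(p-\gamma)$, by passing to supports. If $\beta(p)>h$, they are all contractible, and so $\eta(W(p))=\infty$.

*Step 2. For $p\in T^{(h)}$, the poset $V(p)=W(p)\cap U^{(h)}$ satisfies $\eta(V(p))\ge\operatorname{rk}p-1$.*

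Build $W(p)$ from $V(p)$ by adding the missing elements $u$ from top to bottom. The upper part of the link of $u$ is isomorphic to $W(p-\bar u)$. The lower part is $\{v\in U^{(h)}:0<v\le u\}$, and we claim that it has
$$\eta\ge\alpha(u)+\lfloor\beta(u)/h\rfloor.$$
If $\alpha(u)>0$, this follows from Lemma 3.2, since all slices in the direction of $\Gamma$ are cones. If $\alpha(u)=0$, the lower part is a rank selection of a product of chains. It is then shellable of dimension $\lfloor\beta(u)/h\rfloor-1$ [Bj, Theorem 11.13], and the claim again holds.

Since $h$ divides $\beta(p)$, the claim, (2) and (T1) show that every link has $\eta\ge\operatorname{rk}p-1$. The same bound holds for $W(p)$ by (2). The second part of (T2) completes the step.

*Step 3. For $0\ne\lambda\in T^{(h)}$, we have $\eta((0,\lambda))\ge\operatorname{rk}\lambda-1$.*

We use induction on the rank. Let $V^-$ be $V(\lambda)$ without the elements $u$ with $\bar u=\lambda$. These elements are maximal, and their links are the open intervals $(0,u)$ of $U^{(h)}$.

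The interval $[0,u]$ is the product of an interval of $\Gamma$ and a rank selection of a product of chains. Both factors are Cohen–Macaulay. If both are nontrivial, then $(0,u)$ is homeomorphic to the suspension of the join of their proper parts [Bj, Section 9]. So in all cases $\eta((0,u))\ge\operatorname{rk}\lambda-1$. Step 2 and (T2) now give $\eta(V^-)\ge\operatorname{rk}\lambda-1$.

Consider the map $V^-\to(0,\lambda)$ given by $u\mapsto\bar u$. The preimage of $(0,q]$ is $V(q)$. By Step 2 and induction,
$$\eta(V(q))+\eta((q,\lambda))\ge(\operatorname{rk}q-1)+(\operatorname{rk}\lambda-\operatorname{rk}q-1)=\operatorname{rk}\lambda-2.$$
Lemma 3.1 finishes the proof. ∎

### 3.3 Proofs of Theorem 2.2 and Corollary 2.3

*Proof of Theorem 2.2.* For a positive integer $H$, put
$$T_H=\{(y,d,b)\in G\times\mathbb N^2: d\le Hb,\ y\in J_d\},\qquad\alpha=\deg y-dm,\qquad\beta=b.$$
This is the set of all lattice points of a full-dimensional rational cone. Its part with $\beta=0$ is $\Gamma$, and $K(y,d,b)=K_d(y)$.

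By hypothesis, we can subtract elements of $\Gamma$ from any element of $T_H$ until $\alpha=0$. The elements with $\alpha=0$ are the lattice points in the cone over the $H$th dilate of the rational pyramid
$$\operatorname{conv}\big(\{0\}\cup(\Pi\cap\{\deg=m\})\times\{1\}\big).$$
Some dilate of this pyramid is a normal lattice polytope [BGT]. Let $H_1$ be such a dilation factor. Then $T_{H_1}$ is generated in bidegrees $(1,0)$ and $(0,1)$.

Take $h$ from Criterion I and put $H=hH_1$. Then $T_H\cong T_{H_1}^{(h)}$ is generated by its elements with $\alpha+\beta=1$. So $T_H\cong\Lambda_P$ for a normal polytope $P$ of dimension $\operatorname{rank}G+1$. Criterion I gives (1).

For (2), let $\lambda=(y,1,1)\in T_H$. The interval $(0,\lambda)$ consists of the elements $\gamma$ and $\lambda-\gamma'$ with $\gamma,\gamma'\in K_1(y)$. Given a nonempty chain, let $\gamma$ be its largest element of the first kind and $\lambda-\gamma'$ its smallest element of the second kind. Put $\gamma=0$ or $\gamma'=0$ if that kind is absent.

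Sending the chain to $\gamma+\gamma'$ is an order-preserving map from the poset of chains to $K_1(y)$. On chains contained in $K_1(y)$ it takes the maximum, and this restriction is a homotopy equivalence. Hence $K_1(y)$ is a homotopy retract of $(0,\lambda)$. ∎

For the corollary we need a bound that is uniform in the field.

**Lemma 3.4.** *Let $\Gamma$ and $\Pi$ be as in Corollary 2.3. There is an integer $\theta\geq0$ such that $\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[J_d]\le\theta d$ for all $d\ge1$ and all fields.*

*Proof.* By Gordan's lemma, the monoid $\{(y,d):d\ge0,\ y\in J_d\}$ is generated by the generators $X$ of $\Gamma$ and finitely many elements with $d\ge1$. Let $\theta_0\ge0$ bound $\deg y$ on the latter. Every expression of $(y,d)$ has at least $\deg y-\theta_0d$ summands from $X$. By Lemma 3.3, $D_X(y,d)$ is contractible when $\deg y>(\theta_0+\nu)d$.

The augmented chain complex of $D_X(y,d)$ is the degree $y$ part of the Koszul complex of $\Bbbk[J_d]$ on $X$. So the regularity over the polynomial ring on $X$ is at most $(\theta_0+\nu)d$. Apply (A2). ∎

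*Proof of Corollary 2.3.* If the inequality fails over every field, take the normal triangle with ring $\Bbbk[x,y,z,w]/(xyz-w^3)$. Assume from now on that it holds over some field.

Choose an integer $\ell\ge\max(0,2(\theta-m_0))$. Put $m=m_0+\ell$ and $\Gamma'=\Gamma\times\mathbb N^\ell$, and define the $\Gamma'$-polyhedron
$$\Pi'=\Big\{(y,z)\in\Pi\times\mathbb R^\ell: z_i\ge\tfrac13\text{ for all }i,\quad\deg y+\sum z_i\ge m\Big\}.$$
Let $J'_d$ be the set of lattice points of $d\Pi'$. Then $\Bbbk[J'_d]$ is the truncation in degrees $\ge dm$ of
$$\Bbbk[J_d]\otimes(z_1\cdots z_\ell)^{\lceil d/3\rceil}\,\Bbbk[z_1,\dots,z_\ell].$$
By (A2), $J'_d$ is linear over $\Bbbk$ if and only if
$$\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[J_d]+\ell\lceil d/3\rceil\le d(m_0+\ell).$$

For $d\ge2$ we have $\lceil d/3\rceil\le d/2$, so this holds by Lemma 3.4 and the choice of $\ell$. For $d=1$ it is the inequality in the corollary. In particular, all $J'_d$ are linear over some field, which gives the nonemptiness hypothesis of Criterion II. That criterion yields $P$. ∎

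### 3.4 Proof of Theorem 2.4

Choose an additive map $\phi:\Gamma\to\mathbb N$, positive on the generators, such that $\phi(\gamma)=\phi(\varepsilon)$ with $\varepsilon\in E$ forces $\gamma=\varepsilon$. To obtain one, take an integral linear form that is injective up to the largest rank in $E$, and add a large multiple of the rank function. Put
$$b=\max\phi(E),\qquad h=4b+2,\qquad I=\phi(\Gamma\setminus E)\cup\{b+1,b+2,\dots\}.$$
The set $I$ is disjoint from $\phi(E)$, and it is closed under adding elements of $\phi(E)\cup I$.

Let $\Lambda$ be generated by the vectors $(a,1)$, where $a$ is $0$, the image of a generator of $\Gamma$, or an element of $I\cap[0,h]$. For $i\ge2$, every integer in $((i-1)h,ih]$ is a sum of $i$ integers in $[b+1,h]$. Hence
$$\Lambda=\{(\phi(\varepsilon),j):\varepsilon\in E,\ j\ge\operatorname{rk}\varepsilon\}\cup\{(g,j):g\in I,\ j\ge g/h\}.$$
It follows that the decompositions of $(\phi(\varepsilon),\operatorname{rk}\varepsilon)$ correspond exactly to those of $\varepsilon$. This proves the statement about intervals.

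Let $R$ be the quotient of $\Bbbk[\Lambda]$ by the generator $(0,1)$. By (A1), it suffices to compare $R$ with $\Bbbk[E]$. The algebra $R$ has basis $\phi(E)\cup I$, where $\phi(\varepsilon)$ has degree $\operatorname{rk}\varepsilon$ and $g\in I$ has degree $\lceil g/h\rceil$. The product of two basis elements is their sum if the degrees add up, and zero otherwise.

Since $2b\le h$, the span of $\phi(E)$ is a subalgebra isomorphic to $\Bbbk[E]$. The span of $I$ is a complementary ideal. So $\Bbbk[E]$ is a retract of $R$, and it is Koszul if $R$ is.

For the converse, filter $R$ by the spans of $I\cup\{\phi(\varepsilon):\operatorname{rk}\varepsilon\le i\}$. The associated graded algebra is the fibre product of $\Bbbk[E]$ and $R'=\Bbbk\oplus\Bbbk I$. By (A1), it remains to show that $R'$ is Koszul.

The basis element $h$ is a linear non-zero-divisor of $R'$. The quotient by it has basis $I\cap[1,h-1]$ in degree one, basis $\{h+j:1\le j\le b,\ j\notin I\}$ in degree two, and nothing in higher degrees. Let $x$ be the basis element $2b+1$. Then $x^2=0$, and $h+j$ is the product of $x$ and $2b+1+j$. So the quotient is standard graded, and its maximal ideal satisfies $\mathfrak m^2=x\mathfrak m$. An algebra with a linear form $x$ such that $x^2=0$ and $\mathfrak m^2=x\mathfrak m$ is Koszul, by a lemma of Conca; see [AIS]. ∎

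## 4 Preliminaries on stack algebras and linear systems

**Stack algebras.** Let $L=L_1\sqcup\dots\sqcup L_s$ be a finite set of *letters*, divided into classes. Define
$$A(L)=\Bbbk[L]/(xy:x,y\text{ in the same class}),$$
$$\mathcal D(L)=\Bbbk\langle L\rangle/(xy+yx:x,y\text{ in different classes}),$$
where $x=y$ is allowed in the first line. The algebra $\mathcal D(L)$ has a basis of products $w_1\cdots w_s$, with $w_i$ a word in $L_i$. Write $x^\top$ for the transpose, in this basis, of left multiplication by $x$.

Over $A(L_i)$, the field has a linear free resolution with a basis of words, in which the differential moves the first letter into the coefficient. The tensor product of these resolutions resolves $\Bbbk$ over $A(L)$. So $A(L)$ is Koszul, and $\operatorname{Tor}^{A(L)}(M,\Bbbk)$ is the homology of
$$M\otimes\mathcal D(L),\qquad\partial(v\otimes w)=\sum_{x\in L}xv\otimes x^\top w.\tag{3}$$
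A nonzero module in nonnegative degrees has regularity $0$ exactly when (3) has no homology in $M_j\otimes\mathcal D(L)$ for $j\geq1$.

**Linear systems.** Let $U_1,\dots,U_s$ be disjoint alphabets with at most two *symbols* each, and put $D=\Bbbk\langle U_1\rangle\otimes\dots\otimes\Bbbk\langle U_s\rangle$. A *system* is a finite list of equations
$$u_1g_{j_1}+\dots+u_rg_{j_r}=0,$$
where the $u_i$ are symbols and the $g_j$ are unknowns. Terms may be repeated, and every unknown must occur. The system is *singular over $\Bbbk$* if it has a nonzero solution with entries in $D$.

**Proposition 4.1.** *For every recursively enumerable set $\mathcal S$ of primes, there is a system that is singular over $\Bbbk$ if and only if $\operatorname{char}\Bbbk\in\mathcal S$.*

*Proof.* Counter machines compute all partial recursive functions [Mi]. So there is a deterministic counter machine which, started with counters $(p,0,\dots,0)$, halts exactly when $p\in\mathcal S$, and then has counters $(p,p,0,\dots,0)$. Add a last counter, numbered $s$ and called the clock. Insert an increment of the clock after every instruction.

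Let $U_i=\{\mathsf p_i,\mathsf z_i\}$. A *configuration* is a product $qw$ of a state and a monomial of $D$. The value of counter $i$ is the length of the initial run of $\mathsf p_i$ in the $i$th word of $w$. Increments, decrements and successful zero tests become rules
$$q\to q'\mathsf p_i,\qquad q\mathsf p_i\to q',\qquad q\mathsf z_i\to q''\mathsf z_i.$$

Add a state $q_0$, from which a chain of zero tests of counters $2,\dots,s$ leads to the initial state. Let $q_1$ be the halting state, and add states $q_2,q_3$ with the rules
$$\begin{aligned}
q_1\mathsf p_2&\to q_1+q_2,& q_2\mathsf p_2&\to q_2,& q_3\mathsf p_s&\to q_3,\\
q_1\mathsf z_2&\to q_2\mathsf z_2,& q_2\mathsf z_2&\to q_3\mathsf z_2,& q_3\mathsf z_s&\to q_0\mathsf z_s.
\end{aligned}$$
Multiplying the rules on the right by monomials defines a directed graph on configurations. The rule with a sum gives two outgoing arcs. At most one rule applies to each configuration, and we call the configuration *active* if one does.

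Every directed cycle passes through the state $q_0$. Indeed, the clock grows inside the machine, and the loops at $q_1,q_2,q_3$ decrease a counter. Suppose that $c=q_0w$ lies on a cycle and has first counter $p$. Then $c$ passes the zero tests and the machine halts, so $p\in\mathcal S$. At $q_1$ the path splits into exactly $p+1$ paths, all of which return to $c$. Thus the configurations reachable from $c$ form a finite strong component, and this component becomes acyclic when $c$ is deleted.

Introduce an unknown $g_\ell$ for each rule $\ell\to r$, and consider the equation
$$\sum_{\ell\to r}(\ell-r)\,g_\ell=0\tag{4}$$
in the free right $D$-module on the states. Putting $f=\sum\ell g_\ell$ identifies its solutions with the finitely supported functions $f$ on configurations that vanish off the active ones and satisfy
$$f(c')=\sum_{c''\to c'}f(c'')\quad\text{for every }c'.$$

Let $f\ne0$ be such a function. Choose a strong component that meets its support and cannot be reached from any other such component. It must contain a cycle, so it is the component of some $c$ as above. On it, $f(c')$ equals $f(c)$ times the number of paths from $c$ to $c'$ that do not return to $c$. Therefore $f(c)\ne0$ and $f(c)=(p+1)f(c)$. So $\operatorname{char}\Bbbk=p\in\mathcal S$.

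Conversely, if $\operatorname{char}\Bbbk=p\in\mathcal S$, the same path count starting from $c=q_0\mathsf p_1^p\mathsf z_1\cdots\mathsf z_s$ is a nonzero solution.

Finally, (4) consists of one equation for each state, with coefficients $\pm1$ and $\pm u$ for symbols $u$. Replace the coefficient $1$ by a new symbol $\mathsf o$ forming its own alphabet. This is homogenization by a central variable, so it preserves the existence of a nonzero solution. Then replace each $-g_\ell$ by a new unknown $g'_\ell$, subject to $\mathsf og_\ell+\mathsf og'_\ell=0$. The result is a system in our sense. ∎

## 5 Proof of Theorem 1.1

### 5.1 The reduction

Let $\Gamma=C\cap G$ be normal. A *two-level set* is a finite set $N=Q\cup R\subset G$, with $Q\neq\emptyset$ in degree $0$ and $R$ in degree $1$. It defines a $\Bbbk[\Gamma]$-module $\Bbbk[N]$ with basis $N$, in which $\gamma$ sends $v$ to $v+\gamma$ if this lies in $N$, and to zero otherwise.

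**Lemma 5.1.** *For every system, there are*

* *a normal monoid $\Gamma$ that is Koszul over every field, with a two-level set $N$, and*
* *a finite lower set $E$ in another homogeneous monoid, containing all its generators,*

*such that the following are equivalent for every field: the system is not singular; $\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[N]=0$; the algebra $\Bbbk[E]$ is Koszul.*

**Lemma 5.2.** *Let $\Gamma$ be normal and Koszul over every field, and let $N$ be a two-level set. There is a normal polytope $P$ such that $\Bbbk[\Lambda_P]$ is Koszul if and only if $\operatorname{reg}_{\Bbbk[\Gamma]}\Bbbk[N]=0$.*

*Proof of Theorem 1.1, assuming the lemmas.* Clearly (2) and (3) each imply (1).

Assume (1). A characteristic is bad exactly when some open interval has homology below its top dimension in that characteristic. If $0$ is bad, then so is every prime, by the universal coefficient theorem. Otherwise, we can list the bad primes by running through all pairs of an interval and a prime. This proves (4).

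Assume (4). The set of all characteristics is realized by the triangle in the proof of Corollary 2.3 and by the plane cubic with exponents $0,1,3$. For a recursively enumerable set of primes, take the system from Proposition 4.1 and apply Lemma 5.1. Lemma 5.2 then gives (2), and Criterion III gives (3). ∎

### 5.2 Proofs of Lemmas 5.1 and 5.2

*Proof of Lemma 5.1.* Introduce *auxiliary indices*: one index $\rho_j$ for each unknown, one index $\sigma_i$ for each equation, and two indices $a_t,b_t$ for each term $t$.

**The monoid.** Let $G=\mathbb Z\oplus\bigoplus\mathbb Z^2$, with one plane for each alphabet and one for each auxiliary index. Assign to the symbols $u$ of an alphabet distinct coordinate vectors $\mathbf e_u$ of its plane. Assign to an auxiliary index $x$ one coordinate vector $\mathbf e_x$ of its plane. Let $\|y\|$ be the sum of the maximum norms of $y$ in all the planes, and put
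$$\Gamma=\{(n,y)\in G:\|y\|\le n\}.$$
This monoid is generated in degree one, so it is normal. Its generators are $c=(1,0)$ and, in each plane, the eight boundary points of a square.

Our letters $L$ are the generators
$$u^\pm=(1,\pm\mathbf e_u)\quad\text{for symbols }u,\qquad x=(1,\mathbf e_x)\quad\text{for auxiliary indices }x.$$
They are midpoints of sides of the squares. Two letters belong to the same class if they lie in the same plane.

Put $B=\Bbbk[\Gamma]$. The ring $B/(c)$ is a tensor product with one factor for each square. In that factor, two points that do not lie on a common side have product zero, and $w^2=vv'$ for a side with midpoint $w$ and ends $v,v'$. These relations form a Gröbner basis with leading terms $w^2$, because the standard monomials $v^iv'^j$ and $wv^iv'^j$ correspond bijectively to $\mathbb Z^2$. Hence $B/(c)$ and $B$ are Koszul.

Killing all generators other than the letters gives $A(L)$, both in $B/(c)$ and in its initial degeneration. Over a ring with quadratic monomial relations, every ideal generated by variables has a linear resolution. Betti numbers can only increase under the degeneration; see [CDR] for both facts. Thus $A(L)$ has regularity $0$ over $B/(c)$. Applying (A3) twice, an $A(L)$-module has a linear resolution over $B$ if and only if it has one over $A(L)$.

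**The two-level set.** Consider a term $t$, equal to $ug_j$, in equation $i$. Abbreviate $\rho_j,\sigma_i,a_t,b_t$ to $\rho,\sigma,a,b$. Define ten points of $G$ by the following table, with all other coordinates zero.

| | $v_0$ | $v_1$ | $v_2$ | $v_3$ | $v_4$ | $v_5$ | $v_6$ | $v_7$ | $v_8$ | $v_9$ |
|---|---|---|---|---|---|---|---|---|---|---|
| degree | 1 | 0 | 1 | 0 | 1 | 0 | 1 | 0 | 1 | 0 |
| $\mathbf e_\rho$ | 1 | 1 | 1 | 1 | 1 | 0 | 0 | 0 | 0 | 0 |
| $\mathbf e_\sigma$ | 0 | 0 | 0 | 0 | 1 | 1 | 2 | 2 | 2 | 2 |
| $\mathbf e_a$ | 0 | −1 | −1 | −1 | −1 | −1 | −1 | −1 | 0 | 0 |
| $\mathbf e_b$ | 0 | 0 | 1 | 1 | 1 | 1 | 1 | 1 | 1 | 0 |
| $\mathbf e_u$ | 0 | 0 | 0 | −1 | −1 | −1 | −1 | 0 | 0 | 0 |

The point $v_0$ depends only on the unknown, and $v_9$ depends only on the equation. Let $N=Q\cup R$ be the union of these paths over all terms. For consecutive points, the point of degree one minus the point of degree zero is, in order,
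$$a,\ b,\ u^+,\ \sigma,\ \rho,\ \sigma,\ u^-,\ a,\ b.$$

All other pairs of points of $N$ are at $\|\cdot\|$-distance at least $2$. Within one path this is read from the table. The points $v_2,\dots,v_7$ differ from all points off their path in both $\mathbf e_a$ and $\mathbf e_b$. The remaining pairs are separated by their $\rho$- and $\sigma$-coordinates, except for two points $v_1$ or two points $v_8$, which are separated by their $a$- or $b$-coordinates. Hence only the listed letters act nontrivially, and $\Bbbk[N]$ is an $A(L)$-module generated in degree $0$.

By (3), its regularity is $0$ exactly when $\Bbbk Q\otimes\mathcal D(L)\to\Bbbk R\otimes\mathcal D(L)$ is onto. Transposing in each degree, this says that the equations
$$\sum_{x\in L:\ q+x\in R}x\,f_{q+x}=0\qquad(q\in Q)\tag{5}$$
have no nonzero solution $(f_v)_{v\in R}$ in $\mathcal D(L)$.

Each auxiliary letter anticommutes with all other letters, so we can invert the auxiliary letters. Call the resulting ring $\mathcal D'$. Denominators can be cleared on the right, so passing to $\mathcal D'$ does not affect the existence of a nonzero solution.

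Along one path, write $f_k$ for $f_{v_k}$. The equations at $v_1,v_3,v_5,v_7$ are
$$af_0+bf_2=0,\quad u^+f_2+\sigma f_4=0,\quad\rho f_4+\sigma f_6=0,\quad u^-f_6+af_8=0.$$
They determine $f_2,f_4,f_6,f_8$ from $f_0$. The contribution of the path to the equation at $v_9$ is
$$bf_8=b\,a^{-1}u^-\sigma^{-1}\rho\,\sigma^{-1}u^+b^{-1}a\,f_0=\pm\,\sigma^{-2}(u^-u^+)\,\rho f_0.$$
The sign is the same for every term, since it comes from the same reordering. Put $g_j=\rho f_0$ and identify the symbol $u$ with the block $u^-u^+$. Then (5) becomes the given system, with unknowns in $\mathcal D'$.

The blocks have even length and generate a copy of $D$. Every word in one class factors uniquely as a product of blocks followed by a word that does not start with a block. So $\mathcal D'$ is a free left $D$-module, and the system has a nonzero solution in $\mathcal D'$ if and only if it has one in $D$. This proves the equivalence of the first two conditions.

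**The lower set.** Take the homogeneous submonoid of $G\oplus\mathbb Z$ generated by $L\times\{0\}$ and $Q\times\{1\}$. Let $E$ consist of $N\times\{1\}$ and the sums of letters from pairwise different classes, including the empty sum.

Such a sum has no other expression in letters. Indeed, it determines the number of letters, the multiplicities of the auxiliary letters, and each difference $\#u^+-\#u^-$, and it contains no pair $u^+,u^-$. The elements of $N\times\{1\}$ have rank at most two. Hence $E$ is a lower set, and
$$\Bbbk[E]=A(L)\ltimes\Bbbk[N](-1).$$
Now (A4) gives the equivalence with the third condition. ∎

*Proof of Lemma 5.2.* Translate $N$ into $\Gamma$, and let $\delta\ge0$ be the new degree of $Q$. Put $B=\Bbbk[\Gamma]$. We must detect whether $\operatorname{reg}_B\Bbbk[N]\le\delta$.

The sets $I_1=N+\Gamma$ and $I_2=I_1\setminus N$ are ideals of $\Gamma$, and $\Bbbk[N]=\Bbbk[I_1]/\Bbbk[I_2]$. For $i=1,2$, choose finitely many generators $g_v$ of $I_i$, indexed by $v\in V_i$. Put $V=\{*\}\sqcup V_1\sqcup V_2$ and $g_*=0$.

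Let $\Sigma$ be the complex with the two facets $\{*\}\cup V_2$ and $V_1\cup V_2$. For $y\in\Gamma$, let $\Sigma_y$ be its induced subcomplex on $\{v:g_v\le y\}$. This is a point if $y\notin I_1$, a cone if $y\in I_2$, and the disjoint union of a point and a simplex if $y\in N$.

For $n\ge1$, let $\Pi_n$ be the set of $(y,x)\in C\times\mathbb R_{\ge0}^{V\times[n]}$ such that
$$y+(x_{vi}-1)g_v\in C\quad(v\in V),\qquad x_{*i}+x_{vj}\ge1\quad(v\in V_1)$$
for all $i,j\in[n]$. This is a $(\Gamma\times\mathbb N^{V\times[n]})$-polyhedron. Let $M_n$ be the module spanned by its lattice points. Since $\Gamma$ is normal, a point $(y,x)\in\Gamma\times\mathbb N^{V\times[n]}$ lies in $\Pi_n$ exactly when $\{v:\min_ix_{vi}=0\}$ is a face of $\Sigma_y$.

First consider the ideal $M_1\subseteq B[x]$, where $x=(x_v)_{v\in V}$. Take its Koszul complex on the variables $x$, in $x$-degree $a\in\mathbb N^V$. If some $a_v\ge2$, it is exact, because multiplication by $x_v$ is bijective between the components involved.

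For $a=\mathbf 1$, its part of $\Gamma$-degree $y$ is the augmented chain complex of $\Sigma_y$, with a face $F$ in position $|F|$. So its only homology lies in position one. This homology is spanned by the classes $[v]-[*]$ with $v\in V_1$, and it is isomorphic to $\Bbbk[N]$ as a $B$-module. Therefore
$$\operatorname{Tor}_i^{B[x]}(M_1,\Bbbk)_{a=\mathbf 1}\cong\operatorname{Tor}^B_{i-1}(\Bbbk[N],\Bbbk),\tag{6}$$
and all other nonzero components of $\operatorname{Tor}$ have $|a|\le|V|-1$.

The module $M_n$ is obtained from $M_1$ by the flat substitution $x_v\mapsto x_{v1}\cdots x_{vn}$. This preserves the minimal resolution and multiplies the total $x$-degrees by $n$. By (6), the component $a=\mathbf 1$ contributes
$$n|V|+\operatorname{reg}_B\Bbbk[N]-1$$
to the regularity of $M_n$.

By Lemma 3.4, $\operatorname{reg}M_1\le\theta$ over every field. So the other components contribute at most $n(|V|-1)+\theta$. For $n=\theta+1$ we obtain
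$$\operatorname{reg}M_n\le n|V|+\delta-1\iff\operatorname{reg}_B\Bbbk[N]\le\delta.$$
Apply Corollary 2.3 to $\Pi_n$. ∎

## 6 Relation of Koszulness and shellability

### 6.1 A monoid for every pure complex

Let $\Delta$ be a pure simplicial complex whose facets are $r$-element subsets of $[n]$, with $r\ge1$. Elements of $[n]$ need not be vertices, so we may assume that $n\ge2r$.

**Theorem 6.1.** *There are a normal polytope $P$ of dimension $n+1$ and a monomial curve $\Lambda$ with the following properties.*

1. *In either sense, $\Lambda_P$ is Cohen–Macaulay if and only if $\Delta$ is.*
2. *$\Lambda$ is Cohen–Macaulay over $\Bbbk$ if and only if $\Delta$ is.*
3. *Both monoids contain an interval $I_\Delta$ of rank $r+1$, computable from $\Delta$, whose proper part has $\Delta$ as a homotopy retract.*

*Proof.* Put $m=n-r$, so that $2m\ge n$. Write $x(F)=\sum_{i\in F}x_i$. Take $\Gamma=\mathbb N^n$ and
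$$\Pi=\{x\in\mathbb R^n_{\ge0}:x([n])\ge m,\quad x(F)\ge\tfrac13\text{ for every }F\notin\Delta\}.$$

Let $x\in J_d$, and put $e=x([n])-dm$ and $t=\lceil d/3\rceil$. Passing to supports shows that $K_d(x)$ is homotopy equivalent to the $(e-1)$-skeleton of
$$K'=\{S\subseteq[n]:x-\mathbf 1_S\ge0,\quad(x-\mathbf 1_S)(F)\ge t\text{ for every }F\notin\Delta\}.$$
There are three cases.

* Some $x_i>t$. Then $K'$ is a cone with apex $i$, so $\eta(K_d(x))\ge e$.
* All $x_i\le t$, and $d\ne1$. Then $x([n])\le nt\le nd/2\le dm$, so $e=0$.
* All $x_i\le t$, and $d=1$. Then $x=\mathbf 1_{[n]\setminus F}$ for a face $F$, we have $e=r-|F|$, and $K_1(x)$ is the poset of nonempty faces of $\operatorname{lk}F$.

Thus $J_d$ is linear for $d\ne1$, and $J_1$ is linear if and only if $\Delta$ is Cohen–Macaulay. Purity gives the nonemptiness hypothesis of Criterion II, and that criterion proves (1). For a suitable $H$, the polytope is
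$$P=\Big\{(x,d)\in\mathbb R_{\ge0}^{n+1}:0\le x([n])-md\le1-\frac dH,\quad3x(F)\ge d\text{ for every }F\notin\Delta\Big\}.$$

For the curve, take the homogeneous monoid generated by the vectors $(\mathbf e_i,0)$ and by the vectors $(\mathbf 1_{[n]\setminus F},1)$ for the facets $F$. Let $E$ be the lower set of its $0/1$-vectors. Then $\Bbbk[E]=A(L)\ltimes M(-1)$, where $L=\{x_1,\dots,x_n\}$ has singleton classes. The module $M$ has a basis element $v_F$ of degree $r-|F|$ for each face $F$. The letter $x_i$ sends $v_F$ to $v_{F\setminus\{i\}}$ if $i\in F$, and to zero otherwise.

The complex (3) splits according to the value of $a=b-\mathbf 1_F$ on its basis elements $v_F\otimes x^b$. The summand for $a$ is indexed by the faces containing $F_0=\{i:a_i=-1\}$. After changing the signs of some basis elements, it is the augmented chain complex of $\operatorname{lk}F_0$. So $\operatorname{reg}M=0$ if and only if $\Delta$ is Cohen–Macaulay over $\Bbbk$. Now (A4) and Criterion III prove (2).

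Finally, let $I_\Delta$ be the interval $[0,(\mathbf 1,1)]$ of $E$. It consists of the vectors $(\mathbf 1_F,0)$ and $(\mathbf 1_{[n]\setminus F},1)$ with $F\in\Delta$. It occurs in $\Lambda$ by Criterion III. It is also the interval of $\Lambda_P$ used in Criterion II for $y=\mathbf 1$, and $K_1(\mathbf 1)$ is the face poset of $\Delta$. This proves (3). ∎

### 6.2 Proof of Theorem 1.2

For (1), apply Theorem 6.1 to the six-vertex triangulation of the real projective plane. Here $n=6$ and $r=3$, and the complex is Cohen–Macaulay exactly when $\operatorname{char}\Bbbk\ne2$.

For the other parts, we associate a complex with a finite presentation of a group $\pi$. Triangulate the presentation complex, using at least three vertices. Whenever the link of a vertex $v$ is disconnected, choose vertices $a,b$ in different components of that link, and attach a cone with a new apex over the path $a,v,b$. This preserves the homotopy type. It merges two components of the link of $v$, creates no new component in any other link, and gives the new vertex a connected link.

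The process therefore ends with a connected complex $\Delta$ that has connected vertex links and fundamental group $\pi$. It is pure of dimension two, since an edge in no triangle would be a whole component. Thus $\Delta$ is Cohen–Macaulay over $\Bbbk$ exactly when $H_1(\Delta;\Bbbk)=0$, and it is homotopy Cohen–Macaulay exactly when $\pi$ is trivial.

For (2), let $\pi$ be a nontrivial perfect group, such as the alternating group $A_5$. Both monoids of Theorem 6.1 are then Koszul over every field. The proper part of $I_\Delta$ is two-dimensional and has $\Delta$ as a homotopy retract, so it is not simply connected.

For (3), suppose that every homotopy Cohen–Macaulay normal monoid were shellable. If $\pi$ is trivial, then $\Lambda_P$ is homotopy Cohen–Macaulay, so $I_\Delta$ would be shellable. If $\pi$ is nontrivial, then the proper part of $I_\Delta$ is not simply connected, so $I_\Delta$ is not shellable. The finite poset $I_\Delta$ is computable from the presentation, and its shellability can be decided by trying all orders of its maximal chains. We could therefore decide whether a finitely presented group is trivial, contrary to the Adian–Rabin theorem [Ra]. ∎
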